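\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Del}{\mathrm{Del}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dedit}{d_{\mathrm{edit}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\WC}{\mathrm{WC}}
\newcommand{\Align}{\texttt{Align}}
\newcommand{\Decode}{\texttt{Decode}}
\newcommand{\Cut}{\texttt{Cut}}
\newcommand{\Main}{\texttt{Reconstruct}}

\title{Sharp Bounds for Average-Case Approximate Trace Reconstruction\\ from Any Number of Traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

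\begin{abstract}
A trace of a binary string is obtained by deleting each bit independently with probability $\delta$. Chen, De, Lee, Servedio and Sinha showed that $M\le\Theta(1/\delta)$ traces determine a random $n$-bit string up to edit distance $n(\delta M)^{\Theta(M)}$, and asked what happens for larger $M$.

We determine the exponent, up to a constant factor, for every $M\ge1/\delta$ and every $\delta$ bounded away from $1$. The best achievable edit distance is $ne^{-\Theta(\Lambda)}$. Here $\Lambda$ is the least $k$ with $kT_\delta(k)\ge M$, and $T_\delta(k)$ is the number of traces needed to distinguish the hardest pair of strings of length at most $k$. The upper bound is achieved in polynomial time. We show that $\Lambda=\Theta(\sqrt{M/\delta})$ for $1/\delta\le M\le\delta^{-5}/\ln^2(1/\delta)$. We also obtain a tight reduction from exact average-case reconstruction to the ordinary worst-case problem. Combined with recent worst-case bounds, it reconstructs a random string from $\exp((\log\log n)^{3+o(1)})$ traces at any fixed deletion rate.
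\end{abstract}

\section{Introduction}

\subsection{Background and prior work}

Write $\Del_\delta(x)$ for the law of the string left after each bit of $x$ is deleted independently with probability $\delta$. A sample from this law is a \emph{trace}. Trace reconstruction \cite{BKKM} is the task of recovering $x$ from independent traces.

\subsubsection{Exact trace reconstruction}

Let $\WC_\delta(k)$ be the number of traces needed to recover an arbitrary $k$-bit string with probability $2/3$. For fixed $\delta$, the upper bound $\exp(O(k^{1/3}))$ of \cite{DOS,NP} was improved to $\exp(\tilde O(k^{1/5}))$ by Chase \cite{Chase}, and to a quasipolynomial by Burudgunte, Valiant and Wang \cite{BVW}. Two recent preprints \cite{OAIlow,OAIup} give
\begin{equation}\label{eq:wc}
k^{\Omega(\log\log k)}\le \WC_\delta(k)\le\exp\big(O(\log^3k\,(\log\log k)^6)\big).
\end{equation}

For a uniformly random $n$-bit source, $O(\log n)$ traces suffice when $\delta=O(1/\log n)$ \cite{BKKM}. For fixed $\delta$, the bound $\exp(O(\log^{1/3}n))$ of Holden, Pemantle, Peres and Zhai \cite{HPPZ} was improved to $\exp(\tilde O(\log^{1/5}n))$ by Rubinstein \cite{Rub}. Lower bounds come from finding hard strings of length $\Theta(\log n)$ inside the source \cite{MPV,HL}.

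Rubinstein's work is the closest known converse to those lower bounds. It reduces the average case to a harder variant of the worst case, with random shifts, false samples and an unbounded unknown suffix. It also loses a polynomial in the number of traces. Worst-case bounds such as \eqref{eq:wc} therefore do not pass through it as black boxes.

\subsubsection{Approximate trace reconstruction}

Here the goal is a string close to the source in edit distance. For a random source and $M\le\Theta(1/\delta)$ traces, Chen, De, Lee, Servedio and Sinha \cite{CDLSS} proved that the optimal distance is $n(\delta M)^{\Theta(M)}$, and gave a polynomial-time algorithm. For fixed $\delta$, Chase and Peres \cite{CP} achieved distance $\eps n$ with $\exp(O(\log^{1/3}(1/\eps)))$ traces. The first open problem of \cite{CDLSS} asks for sharp bounds, in terms of $\delta$ and $M$, beyond $\Theta(1/\delta)$ traces.

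\subsection{Our results}

Let $H^2(P,Q)=1-\sum_y\sqrt{P(y)Q(y)}$ be the squared Hellinger distance, and define
\[
T_\delta(k)=\max_{u\ne u',\ |u|,|u'|\le k}\ \frac1{H^2(\Del_\delta(u),\Del_\delta(u'))},
\qquad
\Lambda=\Lambda(\delta,M)=\min\{k\ge1: kT_\delta(k)\ge M\}.
\]
Up to a constant factor, $T_\delta(k)$ is the number of traces needed to distinguish the hardest pair of strings of length at most $k$. Fix $p_0\in(0,1)$. Unless stated otherwise, constants depend only on $p_0$.

\begin{theorem}[Algorithm]\label{thm:main}
Let $0<\delta\le1-p_0$ and $M\ge1$. There is a randomized $\mathrm{poly}(n)$-time algorithm which, given $n$, $\delta$ and $M$ traces of a uniform $x\in\zo^n$, outputs $\hat x$ such that
\[
\dedit(x,\hat x)\le ne^{-c\Lambda}\qquad\text{with probability }1-n^{-\Omega(1)}.
\]
If $\Lambda\ge C\ln n$, then $\hat x=x$ with probability at least $1-1/n$. If time $\mathrm{poly}(n,2^\Lambda)$ is allowed, then $\E[\dedit(x,\hat x)]\le ne^{-c\Lambda}$ is also achievable.
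\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $0<\delta<1$, $M\ge1/\delta$ and $n\ge9\Lambda$. Every algorithm given $M$ traces of a uniform $x\in\zo^n$ has
\[
\E[\dedit(x,\hat x)]\ge ne^{-32\Lambda}\qquad\text{and}\qquad\Pr[\hat x=x]\le\exp(-ne^{-18\Lambda}).
\]
\end{theorem}

So the optimal expected distance is $ne^{-\Theta(\Lambda)}$ for all $M\ge1/\delta$ and $n\ge9\Lambda$. Together with \cite{CDLSS} and monotonicity in $M$, this gives the order of the exponent for every number of traces. We evaluate the exponent in a range that begins where that of \cite{CDLSS} ends.

\begin{theorem}[Explicit exponent]\label{thm:explicit}
If $\delta\le1/2$ and $1/\delta\le M\le\delta^{-5}/\ln^2(1/\delta)$, then $\Lambda=\Theta(\sqrt{M/\delta})$. Hence the optimal expected edit distance is $n\exp(-\Theta(\sqrt{M/\delta}))$ for $n\ge9\Lambda$.
\end{theorem}

For exact reconstruction, our results show that the lower bound method of \cite{MPV,HL} is tight.

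\begin{corollary}\label{cor:exact}
For $C/\ln n\le\delta\le1-p_0$, the number of traces needed to recover a random $n$-bit string with probability $2/3$ lies between
\[
\Omega\big(\log n\cdot T_\delta(c\log n)\big)\qquad\text{and}\qquad O\big(\log n\cdot T_\delta(C\log n)\big).
\]
If also $\delta\le c(\ln n\ln\ln n)^{-1/3}$, this number is $\Theta(\delta\log^2n)$.
\end{corollary}

The next corollary is the only result that uses \eqref{eq:wc}. Using \cite{BVW} instead gives its last sentence with a different constant in place of $3$.

\begin{corollary}\label{cor:fixed}
For fixed $\delta\in(0,1)$ and large $M$,
\[
\exp\big((\log M)^{1/3-o(1)}\big)\le\Lambda\le M^{O(1/\log\log M)}.
\]
In polynomial time, $\exp((\log\log(1/\eps))^{3+o(1)})$ traces of a random string give edit distance $\eps n$, and $\exp((\log\log n)^{3+o(1)})$ traces give exact reconstruction.
\end{corollary}

\subsection{Discussion and future work}

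We do not have a closed form for $\Lambda$ in the whole range. By the results above, finding one amounts to determining the worst-case complexity of distinguishing two strings, where the gap in \eqref{eq:wc} remains open. We also do not know how far the formula in Theorem~\ref{thm:explicit} extends, although by Corollary~\ref{cor:fixed} it cannot hold for all $M$. The restriction $\delta\le1-p_0$ cannot be dropped: Proposition~\ref{prop:p0} shows that Theorem~\ref{thm:main} is false with constants independent of $p_0$.

\section{Our approach}

\subsection{Overview of the algorithm (Theorem~\ref{thm:main})}

The algorithm recovers overlapping windows of length $\Theta(k)$, where $k=\Theta(\Lambda)$, and glues them together. Each window fails with probability $e^{-\Omega(k)}$.

The procedure \Align{} locates a window in every trace to within $k$ positions. As in \cite{CDLSS,CP}, it compares each trace with a reference trace at decreasing scales. The procedure \Decode{} then runs pairwise tests among all $2^{O(k)}$ candidates for the window. Its input consists of traces with an uncertain start and no marked end. We must show that this makes the tests harder by only a constant factor.

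Suppose the true window $z$ and a candidate $z'$ are hard to distinguish. Since $z$ is random, it contains short, recognizable \emph{landmarks} on both sides of its middle part. A crude estimate of subword counts forces $z'$ to contain the same landmarks. We can afford this estimate because the landmarks have logarithmic length.

We then cut the trace inside each landmark, at a position sampled from a local posterior distribution. The cut need not be at the true position. However, a path-switching argument shows that its joint \emph{distribution} with the trace is almost that of the true position. The piece between the cuts is therefore almost an ordinary trace, under both $z$ and $z'$. By the definition of $T_\delta$, the two strings must agree between the landmarks.

\subsection{Overview of the lower bound (Theorem~\ref{thm:lower})}

The hardest pair of length $O(\Lambda)$ occurs in the source with density $e^{-O(\Lambda)}$. Each occurrence is misread with probability $e^{-O(\Lambda)}$, even if block boundaries are revealed. A counting argument turns this into a bound on edit distance. This combines ideas from \cite{MPV,HL,CDLSS}.

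\subsection{Organization}

Section~\ref{sec:prelim} contains preliminaries. Sections~\ref{sec:align} and~\ref{sec:decode} analyze \Align{} and \Decode, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:lower} proves the lower bounds. Section~\ref{sec:explicit} proves Theorem~\ref{thm:explicit} and the corollaries.

\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Notation.} We write $p=1-\delta$ and $x_{(a,b]}=x_{a+1}\cdots x_b$. Subwords are contiguous. Edit distance counts insertions and deletions. Real arithmetic has unit cost.

\medskip\noindent{\bf Hellinger distance.} The distance $H$ is a metric and does not increase under randomized maps. The \emph{affinity} $1-H^2$ is multiplicative over product measures. For every event $E$,
\begin{equation}\label{eq:hell}
H^2\le\dtv\le\sqrt2H,\qquad Q(E)\le2P(E)+4H^2,\qquad\sum_y\min(P(y),Q(y))\ge\tfrac12(1-H^2)^2 .
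\end{equation}
For strings, $H(u,u')$ means $H(\Del_\delta(u),\Del_\delta(u'))$.

\medskip\noindent{\bf Parameters.} In Sections~\ref{sec:align}--\ref{sec:main}, $k$ is a sufficiently large integer and
\begin{gather*}
q=\lceil100/p_0\rceil,\qquad m=q^6k,\qquad N=q^7k,\qquad L=(q^4-q^2)k,\\
T=T_\delta(N),\qquad\eta=1/(200T),\qquad M_0=\lceil4N/\eta\rceil.
\end{gather*}
For $z\in\zo^N$ and $S\in\{0,\dots,k\}$, consider the law of the first $m$ bits of a trace of $z_{(S,N]}$ (the whole trace, if it is shorter). Let $\cP(z)$ be the set of mixtures of these $k+1$ laws.

\subsection{Useful results}

\begin{lemma}\label{lem:T}
The function $T_\delta$ is nondecreasing and has the following properties.
\begin{enumerate}
\item[(a)] $\max(1,2\delta k)\le T_\delta(k)\le2p^{-k}$, and $T_\delta(k)\le2$ for $k\le1/(4\delta)$. In particular, $\Lambda>1/(4\delta)$ if $M\ge1/\delta$.
\item[(b)] If $u\ne u'$ have length at most $k$, there are $v\ne v'$ in $\zo^{2k+1}$ with $1-H^2(v,v')\ge(1-H^2(u,u'))^2$.
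\item[(c)] $T_\delta(k)=O(\WC_\delta(2k+1))$ and $\WC_\delta(k)=O(kT_\delta(k))$. Also $T_\delta(k)\le\exp(O(k^{1/3}))$ uniformly for $\delta\le1-p_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The likelihood ratio of $\Del_\delta(0^{k-1})$ to $\Del_\delta(0^k)$ is $X/(\delta k)$, where $X$ is the number of deletions from $0^k$. Hence $2H^2\le\chi^2=p/(\delta k)$. For the upper bounds, let $|u|\ge|u'|$. The trace $u$ is impossible under $u'$, so the affinity is at most $\sqrt{1-p^k}\le\min(1-p^k/2,\sqrt{\delta k})$.

(b) If $|u|=|u'|$, pad both with zeros. Otherwise pad $ubu'$ and $u'bu$, where the bit $b$ is chosen to make them differ at position $|u|+1$.

(c) The first bound follows from (b) and \eqref{eq:hell}. For the second, maximum likelihood errs with probability at most $2^k(1-1/T_\delta(k))^M$. The third follows from $\WC_{1-p_0}(k)\le\exp(O(k^{1/3}))$ \cite{DOS,NP}, since we can delete further bits ourselves.
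\end{proof}

\begin{fact}[\cite{CDLSS}]\label{fact:indep}
Let $i_1<\dots<i_t$ and $j_1<\dots<j_t$, with $i_s\ne j_s$ for all $s$. For uniform $x$, the probability that $x_{i_s}=x_{j_s}$ for all $s$ is $2^{-t}$.
\end{fact}

Indeed, the index $\max(i_s,j_s)$ appears in no earlier equation.

\begin{fact}[Two-constants theorem; see \cite{Ran}]\label{fact:two}
There is $\alpha=\alpha(p_0)\in(0,1)$ with the following property. If a polynomial $F$ has $|F|\le A$ on the disc $|\zeta|\le1-p_0/4$, and $|F|\le A\epsilon$ on the interval $[1-p_0,1-p_0/2]$, where $\epsilon\le1$, then $|F(0)|\le A\epsilon^\alpha$.
\end{fact}

\section{The \Align{} algorithm}\label{sec:align}

\subsection{A matching test}

Our test starts from a local correlation statistic, in the spirit of \cite{HPPZ}. Jeong and Pernice \cite{JP} obtained exponentially small errors for a related test and deduced a likelihood bound of the kind in Lemma~\ref{lem:Z}. We give short proofs of the versions we need, uniformly in $\delta$.

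\begin{lemma}\label{lem:match}
For all large $\ell$ there is a deterministic $\mathrm{poly}(\ell)$-time test on pairs of $\ell$-bit strings such that:
\begin{enumerate}
\item[(a)] it accepts two independent uniform strings with probability $e^{-\Omega(\ell)}$;
\item[(b)] it accepts the $\ell$-bit prefixes of two independent traces of an infinite uniform string with probability $1-e^{-\Omega(\ell)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be a large constant. Say that $u,v\in\{\pm1\}^b$ \emph{correlate} if
\[
Q:=\sum_{|s-t|\le b^{2/3}}u_sv_t\ge p_0^2b/4 .
\]
For independent uniform $u,v$ we have $\|Q\|_2=O(b^{5/6})$. Hypercontractivity for degree two gives $\|Q\|_{24}\le23\|Q\|_2$ \cite{OD}. So they correlate with probability $O(b^{-4})$.

Now take two traces of a uniform block of length $qb$. The following hold with probability $1-o(1)$ as $b\to\infty$. Both traces have at least $b$ bits. At least $p_0^2b/2$ of the first $b$ source bits survive in both. By Kolmogorov's inequality, the two counts of retained bits differ by at most $b^{2/3}$ throughout these $b$ positions. Fix such deletions, and let $u,v$ be the $b$-bit prefixes. Then $Q$ has mean at least $p_0^2b/2$. Its variance is $O(b^{5/3})$, since each nonconstant monomial in the source bits occurs at most twice. So $u,v$ correlate with overall probability at least $0.9$.

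Let $h=\lfloor\ell/(qb)\rfloor$ and $h'=\lceil h/2\rceil$. The test accepts if one can choose $h'$ disjoint $b$-bit subwords in each input so that, in left-to-right order, corresponding subwords correlate. Dynamic programming decides this. In case (a), the acceptance probability is at most
\[
\binom{\ell}{h'}^2O(b^{-4})^{h'}\le O(b^{-2})^{h'}\le2^{-h'}.
\]
In case (b), the first $h$ source blocks of length $qb$ land inside both prefixes. Each independently supplies a correlating pair with probability at least $0.9$, so a Chernoff bound applies.
\end{proof}

\begin{lemma}\label{lem:Z}
Let $Z(w,y)=2^{|y|}\Pr[\Del_\delta(w)=y]$. There is $\beta\in(0,1]$ such that for all large $j$, if $w\in\zo^j$ is uniform and $y\sim\Del_\delta(w)$, then $\Pr[Z(w,y)<e^{2\beta j}]\le e^{-2\beta j}$.
\end{lemma}

\begin{proof}
Draw a second trace $y'$ of $w$. Let $E$ be the event that both traces have at least $\lfloor pj/2\rfloor$ bits and the test accepts their prefixes of this length. Then $\Pr[E^c]\le e^{-\Omega(j)}$. By Lemma~\ref{lem:match}(a),
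\[
\Pr[E,\ Z<e^{2\beta j}]\le e^{2\beta j}\sum_{t\le j}\ \sum_{w,\,|y|=t}2^{-j-t}\Pr[E\mid w,y]\le e^{2\beta j}(j+1)e^{-\Omega(j)}.
\]
Take $\beta$ small.
\end{proof}

\subsection{Algorithm \Align}

Let $y^*$ (the reference) and $y$ be independent traces of an infinite uniform string $\tilde x$. Let $\pi^*(i)$ and $\pi(i)$ count the bits they retain from $\tilde x_{(0,i]}$. Fix a bound $n'\ge k$ and a position $0\le i\le n'$. The algorithm is given $y^*$, $y$, $n'$ and $t=\pi^*(i)$.

Call $s\ge0$ an \emph{$\ell$-match} if the test accepts $y^*_{(t,t+\ell]}$ and $y_{(s,s+\ell]}$. Put $\ell_h=2^h\lfloor k/q\rfloor$, and let $h^*$ be least with $\ell_{h^*}>n'$. \Align{} starts with $s=0$. For $h=h^*-1,\dots,0$, it replaces $s$ by the smallest $\ell_h$-match in $[s-\ell_h,s+2\ell_h]$, if there is one. It returns $y_{(s+\ell_0,\,s+\ell_0+m]}$.

For the analysis, let $S$ be the least $j\in[1,k]$ such that $y$ retains position $i+j$ and $\pi(i+j)-\ell_0$ is an $\ell_0$-match. Put $S=k$ if there is none. The \emph{ideal observation at $i$} consists of the first $m$ bits that $y$ retains from $(i+S,i+N]$. We say that \emph{alignment fails at $i$} if either of the following occurs.
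\begin{enumerate}
\item[(A1)] For some $h<h^*$, either $\pi(i)$ is not an $\ell_h$-match, or some $s\in(\pi(i)-3\ell_h,\pi(i)-\ell_h]$ is one.
\item[(A2)] The trace $y$ retains fewer than $\ell_0$ bits of $(i,i+k]$, or fewer than $m$ bits of $(i+k,i+N]$.
\end{enumerate}

\begin{lemma}\label{lem:align}
Given $\tilde x$ and the deletions of $y^*$, the law of the ideal observation lies in $\cP(\tilde x_{(i,i+N]})$. Event \textup{(A1)} occurs at scale $\ell_h$ with probability $e^{-\Omega(\ell_h)}$, and alignment fails with probability $e^{-\Omega(k)}$. If it does not fail, \Align{} returns the ideal observation.
\end{lemma}

\begin{proof}
The first claim holds because $i+S$ is a stopping time for the deletions of $y$.

Lemma~\ref{lem:match}(b) applies to $s=\pi(i)$. For $s\le\pi(i)-\ell_h$, the two tested words come from opposite sides of $i$, so Lemma~\ref{lem:match}(a) applies. A union bound, with a Chernoff bound for (A2), gives the probability estimates.

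Suppose alignment does not fail. By downward induction, after step $h$ the pointer $s$ is the smallest $\ell_h$-match in $(\pi(i)-\ell_h,\pi(i)]$. Indeed, the search range contains this interval and lies above $\pi(i)-3\ell_h$. So at the end $s+\ell_0=\pi(i+S)$, and the last claim follows.
\end{proof}

\section{The \Decode{} algorithm}\label{sec:decode}

The following theorem is the main step of the paper.

\begin{theorem}\label{thm:window}
All but an $e^{-\Omega(k)}$ fraction of $z\in\zo^N$ have the following property. If $z'\in\zo^N$, $P\in\cP(z)$ and $P'\in\cP(z')$ satisfy $H^2(P,P')\le\eta$, then
\[
z'_{(q^2k,\,q^4k]}=z_{(s,s+L]}\qquad\text{for some }s\in[0,2q^2k].
\]
\end{theorem}

With $\alpha$ from Fact~\ref{fact:two} and $\beta$ from Lemma~\ref{lem:Z}, set
\[
\ell=2\Big\lceil\frac{8\ln(NT)}\beta\Big\rceil,\qquad\eps=e^{-\beta\ell/4},\qquad\lambda=\frac{\alpha\beta}{204},\qquad r=\Big\lfloor\frac{\lambda\ell}{\ln(4/p_0)}\Big\rfloor .
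\]
Then $\eps\le(NT)^{-4}\le\eta/10$. Lemma~\ref{lem:T}(c) gives $\ell=O(k^{1/3})$.

\subsection{Probabilistic analysis: landmarks}

Fix $w\in\zo^\ell$ and a string $y$. A \emph{path} is a map $\gamma:\{0,\dots,\ell\}\to\{0,\dots,|y|\}$ with increments in $\{0,1\}$. Its $j$th step has weight $\delta$ if it is flat, and weight $2p\cdot\ind[w_j=y_{\gamma(j)}]$ otherwise. The weight of a path, or of a segment of one, is the product of its step weights.

Call $s\in[0,|y|-\ell]$ a \emph{hit for $w$} if the paths starting at $s$ have total weight at least $e^{\beta\ell}$. This depends only on $w$ and $y_{(s,s+\ell]}$. For fixed $y,s$ and uniform $w$, the total weight has mean $1$. Hence
\begin{equation}\label{eq:hit}
\Pr\nolimits_w[s\text{ is a hit for }w]\le e^{-\beta\ell}.
\end{equation}

Let $w^+$ consist of $w$ with a \emph{flank} of $q\ell$ bits on each side, and take a trace of $w^+$. The \emph{true path} $\pi$ is given by letting $\pi(j)$ count the retained bits up to and including the position of $w_j$, with $\pi(0)$ counting those of the left flank. Define four total weights.
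\begin{itemize}
\item $A_j$ is that of the segments on $\{0,\dots,j\}$ that start within $2\ell$ of $\pi(0)$ and differ from $\pi$ at $0,\dots,j-1$.
\item $A'_j$ is that of the segments on $\{j,\dots,\ell\}$ that start at $\pi(j)$ and differ from $\pi$ at $j+1,\dots,\ell$.
\item $B_j$ is that of the segments from $(0,\pi(0))$ to $(j,\pi(j))$.
\item $B'_j$ is that of the segments from $(j,\pi(j))$ to $(\ell,\pi(\ell))$.
\end{itemize}
The \emph{cost} of the deletion pattern is $1$ if a flank retains fewer than $3\ell$ bits or if $B_\ell<e^{\beta\ell}$. Otherwise it is
\[
\min\Big\{1,\ \sum_{j>\ell/2}\frac{A_j}{B_j}+\sum_{j<\ell/2}\frac{A'_j}{B'_j}\Big\}.
\]
Call $w^+$ \emph{rigid} if its expected cost is at most $\eps$.

\begin{lemma}\label{lem:rigid}
A uniform $w^+$ is rigid with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
Each $B_j$ or $B'_j$ in the sums equals $Z(u,y)$ for a uniform word $u$ of length at least $\ell/2$ and its trace $y$. By Lemma~\ref{lem:Z}, it is at least $e^{\beta\ell}$ except with probability $e^{-\beta\ell}$. Each flank retains $3\ell$ bits except with probability $e^{-\ell}$.

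Fix deletions for which both flanks retain $3\ell$ bits, and fix a segment $\gamma$ counted by $A_j$ or $A'_j$. An upward step at $i$ compares $w_i$ with the source bit of $y_{\gamma(i)}$. These occupy the same source position only if $\gamma$ agrees with $\pi$ at both $i-1$ and $i$, which is excluded. By Fact~\ref{fact:indep}, a segment with $t$ upward steps passes all its comparisons with probability $2^{-t}$. Summing over segments gives $\E A_j\le4\ell+1$ and $\E A'_j\le1$.

The cost therefore has overall mean $O(\ell^2)e^{-\beta\ell}\le\eps^2$. Apply Markov's inequality.
\end{proof}

A position $a$ is a \emph{landmark} of $z\in\zo^N$ if the word $w=z_{(a,a+\ell]}$ satisfies the following.
\begin{enumerate}
\item[(L1)] The flanked word $w^+=z_{(a-q\ell,\,a+\ell+q\ell]}$ is rigid.
\item[(L2)] A trace of $z_{(0,a]}$ contains a hit for $w$ with probability at most $\eps$.
\item[(L3)] A trace of $z_{(a+\ell,N]}$ contains a hit for $w$ with probability at most $\eps$.
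\end{enumerate}
A block $(a-q\ell,a+23q\ell]$ is \emph{good} if $a$ and $a+3q\ell$ are landmarks and no $(r-1)$-bit word occurs twice in the block. The \emph{marker} of the block is the flanked word at $a+3q\ell$. Call $z$ \emph{typical} if each of $(qk,2qk]$ and $(q^5k,2q^5k]$ contains a good block.

\begin{lemma}\label{lem:typical}
A uniform $z$ is typical with probability $1-e^{-\Omega(k)}$.
\end{lemma}

\begin{proof}
Place $h=\lfloor k/(24\ell)\rfloor$ disjoint blocks in one of the two intervals. A block can fail to be good in three ways.

The first is a failure of (L1) or a repeated word. These events are independent across blocks, and have probability $e^{-\Omega(\ell)}$ by Lemma~\ref{lem:rigid} and Fact~\ref{fact:indep}. The second is a failure of (L2), which is determined by the bits up to the end of the block. Given the bits before the block, it has probability at most $2Ne^{-\beta\ell}/\eps\le2\eps$, by \eqref{eq:hit} and Markov's inequality. The third is a failure of (L3), and the same holds for it when we read from right to left.

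If no block is good, at least $h/3$ blocks fail in the same way. This has probability at most $3\cdot2^he^{-\Omega(\ell h)}=e^{-\Omega(k)}$.
\end{proof}

\subsection{First stage: a close candidate contains the markers}

The next proof extrapolates subword counts to deletion rate zero, as in \cite{smooth}. It uses exponential weights, as in \cite{DOS,NP}.

\begin{lemma}\label{lem:marker}
Let $(a-q\ell,a+23q\ell]\subseteq(qk,2q^5k]$ be a good block of $z$, with marker $u$. If $P\in\cP(z)$ and $P'\in\cP(z')$ satisfy $H^2(P,P')\le\eta$, then $u$ occurs in $z'$ within the positions $(pa/4,\,6a/p]$.
\end{lemma}

\begin{proof}
Suppose it does not. Given an observation $Y$, let $\tau-\ell$ be its first hit for $z_{(a,a+\ell]}$. If $\tau$ exists and lies in $[pa/4,2a]$, let $g$ be the source position of $Y_\tau$, let $\xi$ be the part of the source after $g$, and put $Y^+=Y_{(\tau,\tau+k]}$. Otherwise let $\xi$ and $Y^+$ be empty.

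The position $g$ is a stopping time for the deletions, and $2a+k\le m$. So, given $\xi$, the string $Y^+$ is distributed as the first $k$ bits of a trace of $\xi$. The laws of $Y^+$ under $P$ and $P'$ are within total variation distance $\sqrt{2\eta}\le0.1$. We also have two facts.
\begin{enumerate}
\item[(i)] Under $P$, with probability at least $1-3\eps$, $g$ is defined and $a<g\le a+2q\ell$.
\item[(ii)] Under $P'$, with probability $1-e^{-\Omega(k)}$, either $\xi$ is empty, or it has at least $k$ bits and its first $k$ bits do not contain $u$.
\end{enumerate}
For (i), let $\pi$ be the true path of the landmark $a$, in the coordinates of $Y$. Except with probability $3\eps$, the cost is below $1$, there is no hit at or before $\pi(0)-\ell$, and $\pi(0)\ge pa/4$. Then $\pi(0)$ is a hit, so $\pi(0)<\tau\le\pi(0)+\ell$. Thus $g$ lies in the landmark word or its right flank. For (ii), note that $g\ge\tau\ge pa/4$. Also $g\le5a/p$, unless the positions $(k,k+4a/p]$ retain fewer than $2a$ bits.

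In case (i), $u$ starts at offset at most $2q\ell$ in $\xi$ and lies within its first $5q\ell$ bits.

\smallskip\noindent\emph{Case 1: $\delta\le1/(100q\ell)$.} With probability at least $0.95$, none of the first $5q\ell$ bits of $\xi$ is deleted. So the first $5q\ell$ bits of $Y^+$ contain $u$ with probability at least $0.9$ under $P$, and at most $0.1$ under $P'$. This is a contradiction.

\smallskip\noindent\emph{Case 2: $\delta>1/(100q\ell)$.} Now $T\ge2\delta N\ge\sqrt N$. Hence $\ell\le17\ln(NT)/\beta\le51\ln(T)/\beta$, which gives $\sqrt{2\eta}\le e^{-\beta\ell/102}$. Let $\rho=e^{-\lambda/(20q)}$, a constant larger than $1-p_0/2$. For $v\in\zo^r$ define the polynomial
\[
G_v(\zeta)=\E_P\sum_{i_1<\dots<i_r}\rho^{\,i_1-1}\,\zeta^{\,i_r-i_1-r+1}\,\ind[\xi_{i_1}\cdots\xi_{i_r}=v],
\]
and define $G'_v$ in the same way under $P'$. Both are $O((4/p_0)^r)$ on the disc $|\zeta|\le1-p_0/4$.

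Let $\zeta\in[1-p_0,1-p_0/2]$ and $\theta=(\rho-\zeta)/(1-\zeta)\in(0,\rho]$. Since $\zeta+(1-\zeta)\theta=\rho$, a trace $y\sim\Del_\zeta(\xi)$ satisfies
\[
\E_P\sum_{t\ge0}\theta^t\,\ind[y_{(t,t+r]}=v]=(1-\zeta)^rG_v(\zeta),
\]
and likewise under $P'$. The sum lies in $[0,1/(1-\rho)]$.

We can simulate $y$ by keeping each bit of a $\delta$-trace with probability $(1-\zeta)/p\in[p_0/2,1]$. Using only the first $k$ bits of that trace changes the expectation by $e^{-\Omega(k)}$. Indeed, with probability $1-e^{-\Omega(k)}$, every omitted term has $t\ge p_0k/4-r$. Comparing the two laws of $Y^+$ therefore gives $|G_v-G'_v|=O((2/p_0)^re^{-\beta\ell/102})$ on the interval. By Fact~\ref{fact:two},
\begin{equation}\label{eq:counts}
|G_v(0)-G'_v(0)|=O\big((4/p_0)^re^{-\alpha\beta\ell/102}\big)=O(e^{-\lambda\ell}).
\end{equation}

The value $G_v(0)$ is the expected number of occurrences of $v$ in $\xi$, where an occurrence at offset $t$ has weight $\rho^t$. Let $v_0=u_{(0,r]}$. For $1\le j\le|u|-r$, let $v_j$ be $u_{(j,j+r]}$ with its last bit flipped. No such $v_j$ occurs in the good block, because its first $r-1$ bits occur there only once. By (i),
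\[
G_{v_0}(0)\ge\tfrac12\rho^{5q\ell}=\tfrac12e^{-\lambda\ell/4},\qquad G_{v_j}(0)=O(\eps+\rho^{20q\ell})=O(e^{-\lambda\ell})\quad(j\ge1).
\]
By \eqref{eq:counts}, $G'_{v_0}(0)\ge\frac13e^{-\lambda\ell/4}$ and $G'_{v_j}(0)=O(e^{-\lambda\ell})$ for $j\ge1$.

In case (ii), an occurrence of $v_0$ at offset $t\le k/2$ does not extend to $u$. Its first disagreement with $u$ gives an occurrence of some $v_j$ at offset $t+j$. Therefore
\[
G'_{v_0}(0)\le\rho^{-|u|}\sum_{j\ge1}G'_{v_j}(0)+e^{-\Omega(k)}=O(\ell e^{-3\lambda\ell/4}),
\]
which is again a contradiction.
\end{proof}

\subsection{Second stage: cutting at the markers}

Given $w_1,w_2\in\zo^\ell$ and an observation $Y$, the map \Cut{} acts as follows. Independently for $i=1,2$, it samples a path $\gamma_i$ for $w_i$ from among those starting at hits for $w_i$, with probability proportional to weight. It returns $Y_{(\gamma_1(\ell/2),\,\gamma_2(\ell/2)]}$, or the empty string if this is undefined. Let $E_i$ be the event that $Y$ has two hits for $w_i$ at distance at least $2\ell$.

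\begin{lemma}\label{lem:cut}
Let $w_1^+$ and $w_2^+$ be rigid, and suppose they occur disjointly, in this order, within the positions $(k,m]$ of $z'\in\zo^N$. Let $u'$ be the subword of $z'$ between the midpoints of these occurrences. If $Y\sim P'\in\cP(z')$, then
\[
\dtv\big(\Cut(Y),\Del_\delta(u')\big)\le2\eps+P'(E_1)+P'(E_2).
\]
\end{lemma}

\begin{proof}
Every bit retained from $(k,m]$ appears in $Y$. Let $\pi_1,\pi_2$ be the true paths of the two occurrences, in the coordinates of $Y$. Then $Y_{(\pi_1(\ell/2),\,\pi_2(\ell/2)]}$ has exactly the law $\Del_\delta(u')$.

Say that $\gamma_i$ is \emph{tied} if it meets $\pi_i$ at some $j\le\ell/2$ and at some $j'\ge\ell/2$. We first show that
\begin{equation}\label{eq:tied}
\Pr[\gamma_i\text{ is not tied}]\le\eps+P'(E_i).
\end{equation}
Drop the index $i$, and fix deletions for which the cost is below $1$ and $E$ does not occur. Then $\pi(0)$ is a hit, and all hits lie within $2\ell$ of it. So every eligible path uses only bits retained from $w^+$.

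Let $R_j$ be the total weight of the continuations from $(j,\pi(j))$. The eligible paths have total weight at least $B_jR_j$, and those that first meet $\pi$ at $j$ have weight at most $A_jR_j$. So the first meeting is at $j$ with probability at most $A_j/B_j$. For $j=\ell$, this bound also covers the paths that never meet $\pi$. In the same way, factoring out the initial segments, the last meeting is at $j$ with probability at most $A'_j/B'_j$. Thus $\gamma$ is untied with probability at most the cost. Rigidity gives \eqref{eq:tied}.

Now fix the shift $S$, and consider triples (deletion pattern, $\gamma_1$, $\gamma_2$) of positive probability in which both paths are tied. For each $i$, exchange $\gamma_i$ and $\pi_i$ between their first and last meetings. This is the usual switching of intersecting lattice paths.

Since $\gamma_i$ has positive weight, the new deletion pattern produces the same trace. It also has the same number of deletions. Each new $\gamma_i$ has the same start and weight as before, and the meeting times are unchanged. The exchange is therefore a probability-preserving involution. It fixes $Y$ and swaps $\gamma_i(\ell/2)$ with $\pi_i(\ell/2)$ for both $i$.

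So, restricted to the event that both paths are tied, the sampled piece and the true piece have the same law. The lemma follows from \eqref{eq:tied}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
By Lemma~\ref{lem:typical} we may assume that $z$ is typical. Let $w_1^+,w_2^+$ be the markers of its two good blocks. By Lemma~\ref{lem:marker}, they occur in $z'$ within $(k,q^2k]$ and $(q^4k,m]$ respectively. Let $u=z_{(b_1,b_2]}$ and $u'=z'_{(b'_1,b'_2]}$ be the subwords between their midpoints in the two strings.

Conditions (L2) and (L3) give $P(E_i)\le2\eps$. By \eqref{eq:hell}, $P'(E_i)\le4\eps+4\eta$. Apply Lemma~\ref{lem:cut} to both $z$ and $z'$. Under $P$, the output of \Cut{} is within total variation distance $6\eps\le\eta$ of $\Del_\delta(u)$. Under $P'$, it is within $10\eps+8\eta\le9\eta$ of $\Del_\delta(u')$. The same map is used in both cases, so
\[
H(u,u')\le\sqrt\eta+H(P,P')+3\sqrt\eta\le5\sqrt\eta<T^{-1/2}.
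\]
Both strings have length at most $N$. By the definition of $T$, we get $u=u'$. Finally $b_1,b'_1\le q^2k$ and $b'_2\ge q^4k$, so the theorem holds with $s=q^2k+b_1-b'_1$.
\end{proof}

\subsection{Algorithm \Decode}

We use the tests between convex sets of distributions due to Le Cam and Birg\'e \cite{LC,Bir}.

\begin{lemma}\label{lem:decode}
There is a deterministic $2^{O(k)}$-time algorithm \Decode{} with the following guarantee. Let $z$ have the property in Theorem~\ref{thm:window}. Given $M_0$ independent samples from any $P\in\cP(z)$, with probability at least $1-e^{-N}$ it returns $z_{(s,s+L]}$ for some $s\in[0,2q^2k]$.
\end{lemma}

\begin{proof}
For each unordered pair $z_1\ne z_2$ in $\zo^N$, minimize
\[
V(\phi)=\tfrac12\Big(\max_{P_1\in\cP(z_1)}\E_{P_1}\phi+\max_{P_2\in\cP(z_2)}\E_{P_2}\phi^{-1}\Big)
\]
over $\phi:\zo^{\le m}\to[\eta/4,4/\eta]$, to within $\eta/8$. This is a convex program of size $2^{O(k)}$. Call the pair \emph{separated} if the function found has $V(\phi)\le1-\eta/2$.

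For fixed $P_1,P_2$, clipping $\sqrt{P_2/P_1}$ to the allowed range gives
\[
\tfrac12(\E_{P_1}\phi+\E_{P_2}\phi^{-1})\le1-H^2(P_1,P_2)+\eta/4.
\]
By the minimax theorem, a pair that is not separated therefore has some $P_1,P_2$ with $H^2(P_1,P_2)\le\eta$.

For a separated pair, rescale $\phi$ so that both maxima are at most $1-\eta/2$. On samples $Y^{(1)},\dots,Y^{(M_0)}$, declare that $z_2$ loses if $\prod_i\phi(Y^{(i)})<1$, and that $z_1$ loses otherwise. \Decode{} returns $z'_{(q^2k,q^4k]}$ for the first $z'$ that never loses, or $0^L$ if there is none.

By Markov's inequality, the true $z$ loses some test with probability at most $2^N(1-\eta/2)^{M_0}\le e^{-N}$. If it loses none, then $z'$ exists and is not separated from $z$. Apply Theorem~\ref{thm:window}.
\end{proof}

\section{Main algorithm and proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $k=\lfloor(\Lambda-1)/(802q^7)\rfloor$. For the polynomial-time version, cap $k$ at $\lceil C_0\ln n\rceil$ for a large constant $C_0$. We can compute $k$ by exhaustive search in time $2^{O(k)}$.

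If $k$ is below a sufficiently large constant, then $\Lambda=O(1)$ and it suffices to output one trace. Otherwise, $802N<\Lambda$ implies $M>802NT\ge M_0+1$. We use one reference trace and $M_0=\exp(O(k^{1/3}))$ other traces.

Put $\Delta=3q^2k$, $J=\lceil(n+L)/\Delta\rceil$ and $n'=qJ\Delta$. The algorithm \Main{} has four steps.
\begin{enumerate}
\item Prepend $L$ random bits to $x$, and append an infinite random string generated on demand. Call the result $\tilde x$. Simulate deletions on the new bits to obtain traces of $\tilde x$.
\item Set $z_0=\tilde x_{(0,L]}$, which is known. For $j=1,\dots,J$, run \Align{} on each of the $M_0$ traces with $t=j\Delta$. Let $z_j$ be the output of \Decode{} on the results.
\item For $0\le j<J$, let the $j$th \emph{piece} be the part of $z_j$ before the first occurrence of the $k$-bit prefix of $z_{j+1}$. The piece is empty if there is no occurrence.
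\item Concatenate the pieces, and output the bits that lie in positions $(L,L+n]$.
\end{enumerate}
The running time is $\mathrm{poly}(n)\,2^{O(k)}$.

\subsection{Probabilistic analysis}

Call a source position $i\in[0,n']$ \emph{bad} if any of the following holds.
\begin{enumerate}
\item[(B1)] Alignment fails at $i$ for one of the $M_0$ traces.
\item[(B2)] On the ideal observations at $i$, \Decode{} does not return $\tilde x_{(s,s+L]}$ with $s\in[i,i+2q^2k]$.
\item[(B3)] Some $k$-bit word occurs twice in $\tilde x_{(i,i+N]}$.
\item[(B4)] The reference trace retains fewer than $\Delta$ bits of $(i,i+q^3k]$.
\end{enumerate}
Given $\tilde x$ and the reference deletions, the ideal observations are independent and identically distributed. So each event has probability $e^{-\Omega(k)}$, by Lemma~\ref{lem:align}, Theorem~\ref{thm:window}, Lemma~\ref{lem:decode}, Fact~\ref{fact:indep} and a Chernoff bound. As $n'=O(nk)$, the number $X$ of bad positions satisfies $\E X\le ne^{-c_1k}$ for a constant $c_1>0$.

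\begin{lemma}\label{lem:conc}
If $k\le\lceil C_0\ln n\rceil$, then $X\le2ne^{-c_1k/2}$ with probability $1-n^{-\Omega(1)}$.
\end{lemma}

\begin{proof}
If $e^{-c_1k}\le n^{-1/4}$, use Markov's inequality. Otherwise let $g=\lceil\ln^2n\rceil$, so that $g\ge N$ for large $n$. Let $X_i$ indicate that both of the following hold:
\begin{itemize}
\item $i$ is bad for a reason other than (A1) at a scale exceeding $g$;
\item every trace used retains at least $3g$ bits of $(i,i+qg]$ and, if $i\ge qg$, of $(i-qg,i]$.
\end{itemize}
Then $\sum_iX_i\le X$, with equality except with probability $n^{-\omega(1)}$. Each $X_i$ depends only on the bits and deletions within distance $qg$ of $i$. So $\sum_iX_i$ has variance $O(ng)$. By Chebyshev's inequality, it is at most $\E X+n^{3/4}\le2ne^{-c_1k}$ with probability $1-n^{-\Omega(1)}$.
\end{proof}

\subsection{Deterministic analysis}

Let $i_0=0$, and let $i_j$ be the source position of bit $j\Delta$ of the reference trace. Except with probability $e^{-\Omega(n+k)}$ we have $i_J\le n'$. We show that in this case
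\begin{equation}\label{eq:det}
\dedit(x,\hat x)=O(kX).
\end{equation}

Put $s_0=0$. For $j\ge1$ with $i_j$ not bad, write $z_j=\tilde x_{(s_j,s_j+L]}$ with $s_j\in[i_j,i_j+2q^2k]$. For bad $i_j$, put $s_j=i_j$. Since $i_{j+1}-i_j\ge\Delta$, the $s_j$ increase, and $s_J\ge n+L$.

Suppose neither $i_j$ nor $i_{j+1}$ is bad. Then $s_{j+1}-s_j\le q^3k+2q^2k\le L-k$, by (B4). By (B3), the $j$th piece is exactly $\tilde x_{(s_j,s_{j+1}]}$.

There are at most $2X$ other pieces, each of length at most $L$. Every position in $[i_j,i_{j+1}-q^3k)$ is bad, by (B4). So the segments $(s_j,s_{j+1}]$ that correspond to these pieces have total length at most $2X(q^3k+2q^2k)+X$.

The concatenation is thus within edit distance $O(kX)$ of $\tilde x_{(0,s_J]}$. One edit changes the subword in positions $(L,L+n]$ by at most two edits. This proves \eqref{eq:det}.

We always have $\dedit(x,\hat x)\le2n$. So without the cap, \eqref{eq:det} gives expected distance $ne^{-\Omega(\Lambda)}$. With the cap there are two cases. If $k=\lceil C_0\ln n\rceil$, then with probability at least $1-1/n$ we have $X=0$ and $i_J\le n'$, so $\hat x=x$. Otherwise $k=\Omega(\Lambda)$, and Lemma~\ref{lem:conc} applies. This proves Theorem~\ref{thm:main}. \qed

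\section{Proof of Theorem~\ref{thm:lower}: lower bound on edit distance}\label{sec:lower}

All constants in this section and the next are absolute, except in the proofs of the corollaries.

\subsection{One block}

Take a pair $u,u'$ attaining $T_\delta(4\Lambda)$. By Lemma~\ref{lem:T}(a), $T_\delta(4\Lambda)\ge8\delta\Lambda>2$. Also $T_\delta(4\Lambda)\ge M/\Lambda$. So $H^2(u,u')\le\min(1/2,\Lambda/M)$.

Lemma~\ref{lem:T}(b) gives two strings of length $8\Lambda+1$ whose $M$-trace laws have affinity at least $(1-H^2(u,u'))^{2M}\ge e^{-4\Lambda}$. By \eqref{eq:hell}, every estimator of a uniform string of this length errs with probability at least
\[
f:=2^{-(8\Lambda+1)}\cdot\tfrac12e^{-8\Lambda}\ge e^{-15\Lambda}.
\]

\subsection{Many blocks}

Split $x$ into $B=\lfloor n/(8\Lambda+1)\rfloor$ blocks and a remainder, and reveal the traces of each part separately. This only helps the algorithm. The parts are independent, so every estimator is exactly right with probability at most $e^{-fB}$. Since $fB\ge ne^{-15\Lambda}/(18\Lambda)\ge ne^{-18\Lambda}$, the second claim of the theorem follows.

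At most $\binom nd^22^d$ strings of length $n$ lie within distance $d$ of any $\hat x$. Indeed, each arises from a fixed one of them by $d$ deletions and $d$ insertions. Guessing one of these strings at random is an exact estimator, so
\[
\Pr[\dedit(x,\hat x)\le d]\le\binom nd^22^de^{-fB}.
\]
Take $d=\lfloor ne^{-30\Lambda}\rfloor$. The logarithm of the prefactor is at most $ne^{-30\Lambda}(60\Lambda+3)\le fB/2$. Therefore
\[
\E[\dedit(x,\hat x)]\ge(d+1)(1-e^{-fB/2})\ge\min\big(\tfrac13ne^{-30\Lambda},\tfrac14fB\big)\ge ne^{-32\Lambda}.
\]
This proves Theorem~\ref{thm:lower}. \qed

\subsection{Deletion rates near one}

\begin{proposition}\label{prop:p0}
There is $c>0$ with the following property. For every $k$ there are $\delta$ and $M$ with $\Lambda(\delta,M)>k$ such that every algorithm has expected edit distance at least $cn$ for all large $n$.
\end{proposition}

\begin{proof}
Fix $k$, let $p\to0$, and take $M=\lceil3kp^{-k}\rceil$. Then $\Lambda>k$ by Lemma~\ref{lem:T}(a). Reveal the traces of blocks of length $b=\lfloor p^{-1/2}\rfloor$ separately.

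A trace of a block has at least $2k+2$ bits with probability at most $(bp)^{2k+2}\le p^{k+1}$. So with probability $1-O(kp)$, all $M$ traces of the block are shorter than this. Their histogram is a sufficient statistic, and it then takes at most $(M+1)^{2^{2k+2}}$ values. The mutual information per block is therefore at most
\[
1+O(kp)\,b+2^{2k+2}\log_2(M+1)=o(b).
\]
For small $p$ and large $n$, the entropy of $x$ given the traces is thus at least $0.9n$.

If the expected distance were at most $cn$, the distance would be at most $d=\lfloor2cn\rfloor$ with probability at least $1/2$. That entropy would then be at most $1+n/2+\log_2(\binom nd^22^d)$, which is below $0.9n$ for small $c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:explicit} and the corollaries}\label{sec:explicit}

The next lemma separates periodic from aperiodic behavior before the first disagreement, as in \cite{Chase}. Locating the end of a periodic stretch is an idea from \cite{lowdel}.

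\begin{lemma}\label{lem:small}
There is $c_0>0$ such that $T_\delta(k)=O(\delta k)$ whenever $\delta\le1/2$, $k\ge1/\delta$ and $\delta^3k\ln(1/\delta)\le c_0$.
\end{lemma}

\begin{proof}
Take two distinct strings of length at most $k$. Adding a common prefix and suffix cannot increase their Hellinger distance. So we may consider strings $x,x'$ of length at least $2k$ whose first disagreement is at $i=k+1$. Put
\[
\sigma=\sqrt{\delta k},\qquad W=\lceil11\sigma\rceil,\qquad R=\big\lceil200\big(\sigma\sqrt{\ln(1/\delta)}+\ln(1/\delta)\big)\big\rceil,\qquad\mu=\lfloor pk\rfloor .
\]
Then $R\ge10W$. For small $c_0$ we have $\delta R\le1/300$, and hence $R\le k/300$. By \eqref{eq:hell}, it suffices to show that the two trace laws have total variation distance $\Omega(1/W)$.

Use the same deletions for both strings, and let $\Pi$ count the retained bits before $i$. Bernstein's inequality gives $\Pr[\Pi<\mu-R]\le\delta$. Call the deletions \emph{clean} if $|\Pi-\mu|\le W$ and none lies within distance $10R$ of $i$. This has probability at least $0.9$. Let $v=x_{(i-3R,i]}$ and $v'=x'_{(i-3R,i]}$.

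Suppose that no occurrence of $v$ in $x'$ ends within $2W$ of $i$. Consider the event that an occurrence of $v$ in the trace ends within $W$ of $\mu+1$. For clean deletions it holds under $x$ and fails under $x'$, so the distance is at least $0.8$. The same argument applies with the strings exchanged.

We may therefore assume that $v$ ends at $i+d$ in $x'$ and that $v'$ ends at $i+d'$ in $x$, where $0<|d|,|d'|\le2W$. If both shifts were negative, both occurrences would lie in the common prefix. We would then have
\[
x_i=x_{i+d}=x_{i+d+d'}=x_{i+d'}=x'_i,
\]
which is false. So by symmetry assume $d>0$.

Say that a string has a \emph{break} at $j$ if its bits at $j$ and $j-d$ differ. The occurrence of $v$ shows that $x'$ has no break in $[i-2R,i+d)$. Hence $x$ has none in $[i-2R,i)$, and has one at $i$.

Let $F$ and $F'$ be the first breaks at or after $\mu-R$ in the two traces ($\infty$ if there is none). Let $\psi$ equal $1$ up to $\mu-W$, equal $0$ from $\mu+4W$ on, and be linear in between.

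Suppose that $\Pi\ge\mu-R$ and nothing in $[i-d,i+d)$ is deleted. This fails with probability at most $3d\delta$. Then either $F=F'\le\Pi$, or $F=\Pi+1$ and $F'\ge F+d$. In both cases $\psi(F)\ge\psi(F')$. For clean deletions the second case holds, and $\psi(F)-\psi(F')\ge d/(5W)$. Therefore
\[
\dtv\ge\E[\psi(F)-\psi(F')]\ge\frac{0.9\,d}{5W}-3d\delta\ge\frac1{6W}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Since $kT_\delta(k)\ge2\delta k^2$, we have $\Lambda\le\lceil\sqrt{M/\delta}\,\rceil$. For the other direction, let $k=\lfloor c\sqrt{M/\delta}\rfloor$ with $c$ small. The upper bound on $M$ gives $\delta^3k\ln(1/\delta)\le c$. If $k\ge1/\delta$, then Lemma~\ref{lem:small} gives $kT_\delta(k)=O(c^2M)<M$, so $\Lambda>k$. Otherwise $c\sqrt{M/\delta}<2/\delta<8\Lambda$, by Lemma~\ref{lem:T}(a). Now apply Theorems~\ref{thm:main} and~\ref{thm:lower}.
\end{proof}

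\begin{proof}[Proof of Corollary~\ref{cor:exact}]
For $k=\lceil C\ln n\rceil$, any $M>kT_\delta(k)$ has $\Lambda>k$, so Theorem~\ref{thm:main} gives exact recovery. For $k=\lfloor(\ln n)/36\rfloor$, the choice $M=\lfloor kT_\delta(k)\rfloor$ has $M\ge k\ge1/\delta$ and $\Lambda\le k$. By Theorem~\ref{thm:lower}, recovery then succeeds with probability at most $e^{-\sqrt n}$. The last claim follows from Lemmas~\ref{lem:T}(a) and~\ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
By Lemma~\ref{lem:T}(c) and \eqref{eq:wc},
\[
k^{\Omega(\log\log k)}\le kT_\delta(k)\le\exp\big((\log k)^{3+o(1)}\big).
\]
Inverting these inequalities gives the bounds on $\Lambda$. Then apply Theorem~\ref{thm:main} with $\Lambda\ge C\ln(1/\eps)$ or with $\Lambda\ge C\ln n$.
\end{proof}

\end{document}
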